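# Local Tate duality and Lichtenbaum–Quillen finiteness for regular ring spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a connective $p$-complete $\mathbb E_1$-ring of finite type and of fp-type at most $n$, whose semisimple residue algebra is a perfect $R$-module. We prove that $TC(R)$ has fp-type at most $n+1$ and satisfies a canonical form of local Tate duality. This holds at all primes and heights, with no commutativity, complex orientation or orientability hypothesis. Both results come from a Koszul duality for $TC$ that holds for every connective ring spectrum of finite type, including the sphere.

## 1. Introduction

Blumberg and Mandell [BM] lifted Tate's local duality and the Tate–Poitou sequence to $K(1)$-local algebraic $K$-theory, in order to study the $K$-theory of the sphere. Their global theorem describes the fiber of the cyclotomic trace. For a connective ring spectrum this fiber depends only on $\pi_0$ and vanishes at chromatic heights $\ge2$. Above height one, therefore, all the information is in $TC$. There are two central predictions about it.

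* **Finiteness** (Ausoni–Rognes; see [AR], [HW, §1]). For suitable $R$ of fp-type $n$, the $p$-completed $K$-theory of $R$ has fp-type $n+1$.
* **Duality** (Rognes [R1, §5]). Local Tate duality has an analogue at higher heights.

We show that the classical notion of regularity suffices for both finite presentation and duality.

### Definitions

Fix any prime $p$. Rings are $\mathbb E_1$-ring spectra, finite spectra are $p$-local, and $THH$ and $TC$ of connective rings are $p$-completed. A spectrum is *degreewise finite* if each homotopy group is a finite $p$-group, and *$\pi$-finite* if it is also bounded. We write $W\le c$ if $\pi_iW=0$ for $i>c$.

Let $D$ denote Spanier–Whitehead duality and $I$ Brown–Comenetz duality, so that $\pi_iIW=\mathrm{Hom}(\pi_{-i}W,\mathbb Q_p/\mathbb Z_p)$. Put
$$\Gamma W=\mathrm{fib}(W\to W[1/p]),\qquad C_n^fW=\mathrm{fib}(W\to L_n^fW).$$
Following [MR], a bounded below $p$-complete spectrum $W$ has *fp-type $\le n$* if $W\otimes V$ is $\pi$-finite for one, hence every, finite $V$ of type $n+1$.

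A nonzero connective ring $R$ is *of finite type* if each $\pi_iR$ is a finitely generated $\mathbb Z_p$-module. Let $k$ be the quotient of $\pi_0R$ by its Jacobson radical. It is a finite semisimple $\mathbb F_p$-algebra. We call $R$ **regular** if it is of finite type and $k$ is a perfect left $R$-module. By a minimal resolution, this is equivalent to boundedness of $k\otimes_Rk$. So $R$ is regular if and only if $R^{op}$ is.

A ring of finite type is regular whenever $k$ has a finite resolution by finitely generated projective $\pi_*R$-modules. This covers $p$-adic integer rings and the $p$-completions of $ku$, $BP\langle n\rangle$ and $k(n)$, with any $\mathbb E_1$-structure inducing the usual homotopy ring. The completions of $ko$ and $tmf$ are also regular, because each maps to a ring with polynomial homotopy that is perfect over it [Ma].

### Results

In Theorems A and B, $R$ is a regular ring of fp-type $\le n$, with $n\ge0$.

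**Theorem A (finiteness).** *$TC(R)$ has fp-type $\le n+1$. The map $TC(R)\to L_{n+1}^fTC(R)$ is an isomorphism on $\pi_i$ for $i\ge1$ and is injective on $\pi_0$.*

**Theorem B (local duality).** *There is a canonical equivalence*
$$TC(R)\simeq\Sigma^{-2}I\,C_{n+1}^fTC(R^{op}).$$
*In particular, for each finite $V$ of type $\ge n+2$ there is a perfect pairing of finite groups*
$$\pi_i(TC(R)\otimes V)\times\pi_{-2-i}(TC(R^{op})\otimes DV)\to\mathbb Q_p/\mathbb Z_p.$$
*If $R$ is an $\mathbb E_\infty$-ring, the pairing is multiplication followed by a trace $\pi_{-2}C^f_{n+1}TC(R)\to\mathbb Q_p/\mathbb Z_p$.*

Reversing the circle gives $TC(R^{op})\simeq TC(R)$. Thus $TC(R)$ is self-dual, up to a shift, in the sense of Mahowald–Rezk.

Regularity cannot be omitted from Theorem A. For example, $TC(\mathbb F_p[x]/x^2)$ is a $\mathbb Z$-module with infinitely many nonzero homotopy groups [HM], so it is not fp. A duality nevertheless survives without regularity. In §5 we define a "compactly supported" theory $TC^c$ for certain coconnective rings.

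**Theorem C (Koszul duality).** *For every ring $R$ of finite type there is a canonical equivalence*
$$TC(R)\simeq\Sigma^{-2}I\,\Gamma\,TC^c(\mathrm{End}_R(k)).$$

For $R=\mathbb S_p$, this identifies $TC(\mathbb S)$ with a shifted Anderson dual of $TC^c$ of the Steenrod algebra spectrum.

**Corollary D.** *Let $R$ be regular of fp-type $\le n$.*

1. *If $\pi_0R$ is commutative, then $K(R)^\wedge_p$ has fp-type $\le n+1$. If $R$ is $\mathbb E_\infty$ and $T(n)\otimes R\ne0$, the fp-type is exactly $n+1$.*
2. *Suppose $n\ge1$, and let $B$ be a ring with the same $T(n)\oplus T(n+1)$-localization as $R$. For $V$ of type $n+1$ with $v_{n+1}$-self map $v$, there is a perfect pairing of finite groups*
$$v^{-1}\pi_i(K(B)\otimes V)\times v^{-1}\pi_{-1-i}(K(B^{op})\otimes DV)\to\mathbb Q_p/\mathbb Z_p.$$

Part (2) applies to $KU$, $KO$, $TMF$, $E(n)$ and $K(n)$. For the Adams summand and $V=V(1)$, it pairs $V(1)$-homotopy groups whose degrees sum to $2p-1$. This is the degree of the fundamental class in $H^3(-;\mathbb F_{p^2}(p+1))$ predicted in [R1, §5]. For $n=0$ and a $p$-adic integer ring, the same proof gives a duality of the form in [BM, Theorem 1.4].

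### Previous work

At height one, the theorem of [BM] was extended to $p=2$ by Cho [Ch] and to smooth proper arithmetic schemes by Braunling [Br]. Bhatt and Lurie refined local Tate duality to the syntomic cohomology of $\mathbb Z_p$ [Bh].

At higher heights, finiteness has been proved for the following families:

* $\ell$ and $ku$ at $p\ge5$, by Ausoni–Rognes and Ausoni [AR, Au];
* $\mathbb E_3$-forms of $BP\langle n\rangle$, by Hahn–Wilson [HW], who asked which other rings satisfy it;
* $ko$ [AKAR], and $MU$-algebra forms of $k(n)$ [AKHW] and of $BP\langle n\rangle$ [AK], using the motivic filtration of [HRW].

Yang [Y] obtained the range $i\ge1$ for $BP\langle n\rangle$. Computations for $tmf$ have been announced by Angelini-Knoll and collaborators.

Devalapurkar, Hahn and Rognes have announced a duality for a class of "higher local number rings", subject to an orientability hypothesis [R2]. Their class includes $BP\langle n\rangle$, $ku$, $ko$, $tmf$ and their unramified extensions. I know this work only from its abstract. Priority for duality in those examples is theirs.

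To my knowledge, the following are new: finiteness for all regular $\mathbb E_1$-rings of finite fp-type, duality for all of them without an orientability hypothesis, and Theorem C. I do not prove the syntomic refinements announced in [R2]. Nor do I prove that $L_{T(n+1)}TC(R)\neq0$ for general noncommutative $R$.

### Method

The Frobenius on $THH(R;M)$ is exact in the bimodule $M$. This reduces the statements we need about finite subgroups of the circle to Bökstedt's calculation for $\mathbb F_p$ (§4). An Adams vanishing line then passes from $C_p$ to the whole circle (§3). The trace is constructed on $TC^c(\mathrm{End}_{\mathbb S}(k))$, which does not depend on $R$ (§5). This is why no orientation is needed.

The importance of the Segal conjecture and of Tate nilpotence for finiteness was shown by Hahn–Wilson and Mathew [HW]. Koszul duality for $THH$ of rings augmented over the sphere is due to Campbell [Ca], who raised the question of its behaviour for $TC$.

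## 2. Background

Let $\mathbb T$ be the circle group. All actions are Borel actions, and we identify $\mathbb T/C_p$ with $\mathbb T$. We use the thick subcategory and periodicity theorems [HS] and the following results.

**(F1)** [NS, §§I.3–I.4, II.4]. For $G=C_p$ or $\mathbb T$ there is a fiber sequence
$$\Sigma^{\dim G}W_{hG}\to W^{hG}\xrightarrow{\mathrm{can}}W^{tG},$$
and $\mathrm{can}$ is lax symmetric monoidal. If $W$ is bounded below and $p$-complete, then $W^{t\mathbb T}\simeq(W^{tC_p})^{h\mathbb T}$. If such a $W$ is cyclotomic, $TC(W)$ is the equalizer of $\varphi,\mathrm{can}\colon W^{h\mathbb T}\rightrightarrows W^{t\mathbb T}$.

**(F2)** (Bökstedt; [HM]; [NS, §IV.4]). We have $\pi_*THH(\mathbb F_p)=\mathbb F_p[\mu]$ with $|\mu|=2$, and the Frobenius is the localization inverting $\mu$. The spectrum $THH(\mathbb F_p)$ is a $\mathbb T$-equivariant $\mathbb Z$-algebra. The groups $TC_i(\mathbb F_q)$ are $\mathbb Z_p$ for $i=0,-1$ and zero otherwise. Finally, $TP_*(\mathbb F_p)$ is even, and $TC_0(\mathbb F_p)\to TP_0(\mathbb F_p)$ is an isomorphism.

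**(F3)** [KMN, Theorem D]. A *pair* $(B,M)$ is a ring with a bimodule. The spectrum
$$T_j(B,M)=THH(B;M^{\otimes_Bj})$$
has a natural $C_j$-action, and there is a natural map $\varphi\colon T_1(B,M)\to T_p(B,M)^{tC_p}$. For $M=B$ it is the cyclotomic Frobenius. We write
$$F(B;M)=\mathrm{fib}(\varphi),\qquad F(B)=F(B;B).$$

The map $\varphi$ is obtained by applying the lax symmetric monoidal Tate diagonal to the cyclic bar construction. It therefore respects external products. So a map of pairs $(B\otimes B',M\otimes M')\to(B'',M'')$ gives a product
$$THH(B;M)\otimes F(B';M')\to F(B'';M'').$$

The same construction applies to $\mathbb N$-graded spectra and to increasingly $\mathbb N$-filtered spectra, using the Tate diagonal $W_s\to(W_s^{\otimes p})^{tC_p}\to((W^{\otimes p})_{ps})^{tC_p}$; compare [AMMN, Appendix A]. It gives maps
$$\varphi\colon T_1(B,M)_s\to(T_p(B,M)_{ps})^{tC_p},$$
whose fibers we denote by $F_s(B;M)$. These maps are compatible with passage to associated graded and underlying objects. They are $\mathbb T$-equivariant when $M=B$.

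**(F4)** [LMMT, CMNN]. For $m\ge2$, the spectrum $L_{T(m)}K(B)$ depends only on $L_{T(m-1)\oplus T(m)}B$. If $B$ is connective, it agrees with $L_{T(m)}TC(B)$.

We also need the duality of Tate cohomology in the following form.

**Lemma 2.1.** *Let $W$ be a bounded above $\mathbb T$-spectrum with $p$-power torsion homotopy groups. Let $G=C_p$ or $\mathbb T$, and put $d=1+\dim G$. The pairing*
$$(IW)^{tG}\otimes W^{tG}\to(I\mathbb S)^{tG}\to\Sigma^d(I\mathbb S)_{hG}\to\Sigma^dI\mathbb S$$
*induces a $\mathbb T/G$-equivariant equivalence $(IW)^{tG}\simeq\Sigma^dI(W^{tG})$.*

*Proof.* By connectivity estimates, orbits and fixed points both commute with limits of Postnikov towers and colimits of Whitehead towers; compare [NS, Lemma I.2.6]. So both sides take $W=\mathrm{colim}_j\,\tau_{\ge-j}W$ to a limit. By exactness we may assume that $W$ is an abelian group $M$, necessarily with trivial action.

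For $G=\mathbb T$ the pairing is the residue pairing of $M^*[t^{\pm1}]$ with $M[t^{\pm1}]$. For $G=C_p$ it is the classical duality $\hat H^i(C_p;M^*)\cong\hat H^{-1-i}(C_p;M)^*$. ∎

## 3. From $C_p$ to the circle

Let $L$ be the standard character of $\mathbb T$, and let $L'=L^{\otimes p}$. Let $a\colon S^0\to S^L$ and $b\colon S^0\to S^{L'}$ be the Euler classes.

For $G=C_p$ or $\mathbb T$, call a $G$-spectrum $W$ *$G$-nilpotent* if $a^m\colon W\to S^{mL}\otimes W$ is $G$-equivariantly null for some $m$; compare [MNN]. These spectra form a thick tensor ideal that contains the induced spectra and is closed under $I$. A $G$-nilpotent $W$ is a retract of $S(mL)_+\otimes W$, so $W^{tG}=0$.

**Lemma 3.1.** *Let $W$ be a finite extension of $\mathbb T$-equivariant $\mathbb Z$-modules. Then $W^{tC_p}$ is $C_p$-nilpotent and $W^{tC_p}/p$ is $\mathbb T$-nilpotent.*

*Proof.* We may assume that $W$ is a $\mathbb Z$-module. The two spectra are then modules over $\mathbb Z^{hC_p}$ and $\mathbb F_p^{hC_p}$ respectively. The Euler class for the residual action is $c_1(L')=pt$, where $t=c_1(L)$. Now $(pt)^2=0$ in $H^*(BC_{p^2};\mathbb Z)$, and $pt=0$ in $H^*(B\mathbb T;\mathbb F_p)$. ∎

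**Proposition 3.2.** *Let $W$ be a $\mathbb T$-spectrum that is $C_p$-nilpotent. There is a nonzero finite $p$-torsion spectrum $U$, with trivial action, such that $W\otimes U$ is $\mathbb T$-nilpotent.*

*Proof.* Suppose that $a^m$ is $C_p$-equivariantly null on $W$. By adjunction, its restriction along $(\mathbb T/C_p)_+\otimes W\to W$ is $\mathbb T$-equivariantly null. The cofiber sequence $(\mathbb T/C_p)_+\to S^0\xrightarrow{b}S^{L'}$ shows that $a^m$ factors through $b$ on $W$. Iterating, and using naturality of $b$, we get for each $j$ a factorization
$$a^{mj}=c_j\circ b^j,\qquad c_j\colon S^{jL'}\otimes W\to S^{mjL}\otimes W.\tag{3.1}$$

*Claim. There are $U$ and $j$ such that, on $U$,*
$$b^j=y\circ a^{mj+1}\quad\text{for some }y\colon S^{(mj+1)L}\otimes U\to S^{jL'}\otimes U.\tag{3.2}$$

Let $\mathcal A$ be the mod $p$ Steenrod algebra. Choose $r$ so that the positive-degree part of $\mathcal A/\!/\mathcal A(r)$ lies in degrees $\ge2m+2$. By Mitchell's theorem [Mi], there is a finite $U$ whose cohomology is nonzero and free over $\mathcal A(r)$. It is $p$-torsion because its Bockstein homology vanishes.

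The module $H=H^*(U\otimes DU)$ is also $\mathcal A(r)$-free. Say it lies in degrees $\ge c$. The surjection
$$\mathcal A\otimes_{\mathcal A(r)}H\cong(\mathcal A/\!/\mathcal A(r))\otimes H\to H$$
has $\mathcal A$-free source. Its kernel is $\mathcal A(r)$-free and lies in degrees $\ge c+2m+2$. Iteration gives the standard vanishing line
$$\mathrm{Ext}^{s,t}_{\mathcal A}(H,\mathbb F_p)=0\quad\text{for }t-s<c+(2m+1)s.$$
Fix $j>\max(0,-c)$. Let $Z$ be a finite spectrum of dimension $\le2mj$. Filtering $H^*Z$ by degree shows that the Adams spectral sequence for $[Z,U\otimes DU]$ vanishes in filtrations $\ge j$. It converges, so every map $Z\to U\otimes DU$ of Adams filtration $\ge j$ is null.

The obstruction to (3.2) is the restriction of $b^j$ to $S((mj+1)L)_+\otimes U$. It is adjoint to a composite
$$Z=\big(S((mj+1)L)_+\otimes S^{-jL'}\big)_{h\mathbb T}\to\mathbb S\to U\otimes DU.$$
Here $Z$ is a Thom spectrum over $\mathbb{CP}^{mj}$, of dimension $2mj-2j$.

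Let $\overline H=\mathrm{fib}(\mathbb S\to\mathbb F_p)$. Since $pt=0$ in $H^2(B\mathbb T;\mathbb F_p)$, the class $b$ lifts equivariantly to $S^{L'}\otimes\overline H$. Thus $b^j$ lifts to $S^{jL'}\otimes\overline H^{\otimes j}$, and $Z\to\mathbb S$ has Adams filtration $\ge j$. So the obstruction vanishes, which proves the claim.

On $W\otimes U$, equations (3.1) and (3.2) give $a^{mj}=u\circ a^{mj}$, where $u=c_j\circ y\circ a$ is an endomorphism of $S^{mjL}\otimes W\otimes U$. The underlying map of $u$ is null, because that of $a$ is. Hence $1-u$ is an equivalence, and $a^{mj}=0$. ∎

## 4. Dévissage in the coefficients

Put $\Psi(B;M)=T_{p^2}(B,M)^{tC_p}$. It carries a residual action of $C_{p^2}/C_p=C_p$.

**Lemma 4.1.** *The functors $T_p(B,-)^{tC_p}$ and $F(B;-)$ are exact, as are their graded and filtered versions. The functor $\Psi(B;-)$ is exact as a functor to the Verdier quotient of $C_p$-spectra by the $C_p$-nilpotent ones.*

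*Proof.* We argue as in [NS, Proposition III.1.1]. A cofiber sequence $M'\to M\to M''$ gives a finite equivariant filtration of $T_j(B,M)$. Its associated graded is a sum indexed by words of length $j$ in $M'$ and $M''$. The bottom piece is $T_j(B,M')$ and the top piece is $T_j(B,M'')$. All other pieces are sums of spectra induced from proper subgroups of $C_j$.

For $j=p$, these other pieces have trivial Tate construction. For $j=p^2$, they are induced from $C_p$, so their $C_p$-Tate constructions are induced $C_{p^2}/C_p$-spectra. ∎

**Lemma 4.2.** *Let $B\to B'$ be a ring map and $P$ a $(B,B')$-bimodule. The map of pairs $(B,P)\to(B',B'\otimes_BP)$ induces an equivalence on every $T_j$, hence on $F$ and $\Psi$. The same holds for $(B,Q)\to(B',Q\otimes_BB')$ when $Q$ is a $(B',B)$-bimodule, and in the graded and filtered settings.*

*Proof.* We have $(B'\otimes_BP)^{\otimes_{B'}j}\simeq B'\otimes_BP^{\otimes_Bj}$, so it suffices to treat $j=1$. Both sides then preserve colimits in $P$. On the generator $P=B\otimes B'$, the map is the identity of $B'$. The other cases are proved in the same way. ∎

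**Lemma 4.3.** *Let $k$ be a finite semisimple $\mathbb F_p$-algebra and $Q$ a $\pi$-finite $k$-bimodule (over $\mathbb S$).*

1. *If $Q$ is discrete, the following products are isomorphisms:*
$$\pi_*THH(\mathbb F_p)\otimes HH_0(k;Q)\to\pi_*THH(k;Q),$$
$$\pi_*F(\mathbb F_p)\otimes HH_0(k;Q)\to\pi_*F(k;Q).$$
2. *The spectra $THH(k;Q)$ and $F(k;Q)$ are degreewise finite. If $Q\le c$, then $F(k;Q)\le c-3$.*
3. *$\Psi(k;Q)$ is $C_p$-nilpotent.*

*Proof.* By Lemma 4.1 we may assume that $Q$ is discrete. The ring $k\otimes_{\mathbb F_p}k^{op}$ is semisimple, so by taking sums and retracts we may assume $Q=k\otimes_{\mathbb F_p}k$. Lemma 4.2 for $\mathbb F_p\to k$ reduces us to the pair $(\mathbb F_p,k)$, and hence to $(\mathbb F_p,\mathbb F_p)$.

For this pair, (1) is trivial and (3) follows from Lemma 3.1. Part (2) follows from (F2), which gives
$$\pi_*F(\mathbb F_p)=\Sigma^{-1}\big(\mathbb F_p[\mu^{\pm1}]/\mathbb F_p[\mu]\big).\tag{4.1}$$
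This is one-dimensional in each of the degrees $-3,-5,-7,\dots$. ∎

**Proposition 4.4.** *Let $R$ be regular of fp-type $\le n$, and put $X=THH(R)$. There is a nonzero finite $U$ of type $\ge n+2$ such that $X^{tC_p}\otimes U$ is degreewise finite and $\mathbb T$-nilpotent.*

*Proof.* A $\pi$-finite $R$-bimodule $M$ is a finite extension of shifts of finite discrete $k$-bimodules $P$. To see this, use the Postnikov filtration and then the powers of the radical on each side.

For such a $P$, regularity implies that $k\otimes_RP$ is $\pi$-finite. Lemmas 4.1–4.3 therefore show that $T_p(R,M)^{tC_p}$ is degreewise finite and that $\Psi(R;M)$ is $C_p$-nilpotent.

Take $M=R\otimes V$ with $V$ of type $n+1$. Exact functors commute with tensoring with $V$. So $T_p(R,M)^{tC_p}\simeq X^{tC_p}\otimes V$, and in the Verdier quotient $\Psi(R;M)\simeq X^{tC_p}\otimes V$. Hence $X^{tC_p}\otimes V$ is degreewise finite and $C_p$-nilpotent.

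Apply Proposition 3.2 to it. Let $U$ be the tensor product of $V$, the finite spectrum so obtained, and any finite spectrum of type $n+2$. ∎

The same dévissage shows that $F(R)\otimes V$ is bounded above. This is the Segal conjecture for $THH(R)$, in the sense of [HW].

## 5. Compactly supported $TC$ and the trace

Call a ring $E$ *admissible* if $E\le0$, $E$ is degreewise finite, and $E_0=\pi_0E$ is a semisimple $\mathbb F_p$-algebra. Call an $E$-bimodule $N$ *admissible* if $N\le0$ and $N$ is degreewise finite.

Filter these objects by $\widetilde N_s=\tau_{\ge-s}N$ for $s\ge0$. The Whitehead filtration is lax monoidal, so $(\widetilde E,\widetilde N)$ is a filtered pair. Define
$$F^c(E;N)=\mathrm{colim}_s\,F_s(\widetilde E;\widetilde N),\qquad F^c(E)=F^c(E;E).$$

**Lemma 5.1.** *Let $N$ be admissible with $N\le-c$, where $c\ge0$.*

1. *$(\mathrm{gr}_s\,T_p(\widetilde E,\widetilde N))^{tC_p}=0$ if $p\nmid s$.*
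2. *The cofiber of $F_{s-1}(\widetilde E;\widetilde N)\to F_s(\widetilde E;\widetilde N)$ is $F_s(\mathrm{gr}\,\widetilde E;\mathrm{gr}\,\widetilde N)$. It is degreewise finite and $\le-c-3$.*

*In particular, $F^c(E;N)\le-c-3$, and its homotopy groups are $p$-power torsion.*

*Proof.* Put $B=\mathrm{gr}\,\widetilde E$, so that $B_s=\Sigma^{-s}\pi_{-s}E$. The functors $(T_p(B,-)_s)^{tC_p}$ and $F_s(B;-)$ are exact, and they vanish on bimodules concentrated in weights $>s$. So it suffices to study them on the single-weight pieces $P=\Sigma^{-w}\pi_{-w}N$ of $\mathrm{gr}\,\widetilde N$, where $w\ge c$.

The ring $B$ acts on $P$ through $B\to E_0$. By Lemma 4.2 we may replace $(B,P)$ by $(E_0,Q)$, where $Q=E_0\otimes_BP$. The normalized bar construction filters $Q$ with pieces
$$\Sigma^q(B_{>0})^{\otimes_{E_0}q}\otimes_{E_0}P.$$
In weight $u$, this piece is a finite group in degree $q-u$, and it vanishes unless $q\le u-w$. Hence $Q_u$ is $\pi$-finite and $\le-w$.

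Use exactness once more to split $Q$ into its weights. The spectrum $T_j(E_0,Q_u)$ is concentrated in weight $ju$. This proves (1), and it shows that $F_s(E_0;Q)=F(E_0;Q_s)$. By Lemma 4.3 the latter is degreewise finite and $\le-w-3$. Finally, (1) gives the identification of the cofiber in (2). ∎

**Lemma 5.2.** *$F^c(E;-)$ preserves fiber sequences of admissible bimodules.*

*Proof.* The functor $\Phi=\mathrm{colim}_sF_s(\widetilde E;-)$ is exact on filtered bimodules. For a filtered bimodule $C$, put $C(1)_s=C_{s-1}$. Then $F_s(\widetilde E;C(1))=F_{s-1}(\widetilde E;C)$, so $\Phi$ inverts the structure map $C(1)\to C$.

Given a fiber sequence $N'\to N\to N''$, let $C$ be the cofiber of $\widetilde N/\widetilde N'\to\widetilde N''$. Then $C_s$ is concentrated in degree $-s$.

Consider the Postnikov $t$-structure on filtered $\widetilde E$-bimodules, in which an object is connective when its $s$-th term is $(-s)$-connective for all $s$. The object $C$ lies in the heart, while $C(1)$ is $1$-connective. So $C(1)\to C$ is null. Since $\Phi$ inverts this map, $\Phi(C)=0$. ∎

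Now put $Y_s=THH(\widetilde E)_s$. Then $Y_0=THH(E_0)$ and $\mathrm{colim}\,Y_s=THH(E)$.

The ring $\mathrm{gr}\,\widetilde E$ lies in the heart of the analogous $t$-structure on graded spectra, so it is a graded $\mathbb F_p$-algebra. Each $\mathrm{gr}_sY$ is therefore a bounded below equivariant $THH(\mathbb F_p)$-module. In particular $Y_s$ is bounded below and $p$-complete, and Lemma 3.1 applies to it.

**Definition 5.3.** Let $\mathcal K(E)$ be the diagram
$$\varphi,\mathrm{can}\colon\quad\mathcal K^0=\mathrm{colim}_s\,Y_s^{h\mathbb T}\ \rightrightarrows\ \mathcal K^1=\mathrm{colim}_s\,Y_s^{t\mathbb T}.$$
Define $TC^c(E)$ to be its equalizer.

For any diagram $K=(K^0\rightrightarrows K^1)$, write $G(K)=\mathrm{fib}(K^0\to K^1\times K^1)$. There is a fiber sequence $G(K)\to\lim K\to K^1$.

Also put $Y^t=\mathrm{colim}_s\,Y_s^{tC_p}$. By definition there is a cofiber sequence of $\mathbb T$-spectra
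$$F^c(E)\to THH(E)\to Y^t.\tag{5.1}$$

**Lemma 5.4.**

1. *The cofiber of $TC(E_0)\to TC^c(E)$ is $\le-3$.*
2. *There are natural equivalences*
$$F^c(E)^{tC_p}\simeq Y^t,\qquad F^c(E)^{t\mathbb T}\simeq\Gamma\mathcal K^1,\qquad\Sigma F^c(E)_{h\mathbb T}\simeq G(\Gamma\mathcal K(E)).$$

*Proof.* (1) Filter $TC^c(E)$ by the equalizers of $Y_s^{h\mathbb T}\rightrightarrows Y_{ps}^{t\mathbb T}$. The zeroth stage is $TC(E_0)$. By Lemma 5.1(1) and (F1), the $s$-th quotient is the equalizer of
$$(\mathrm{gr}_sY)^{h\mathbb T}\rightrightarrows(\mathrm{gr}_{ps}Y)^{t\mathbb T}.$$
For $s\ge1$ the map $\mathrm{can}$ is null here, because $s\le ps-1$. So the quotient is $F_s(\mathrm{gr}\,\widetilde E;\mathrm{gr}\,\widetilde E)^{h\mathbb T}$, which is $\le-3$ by Lemma 5.1(2).

(2) Write $F_s=F_s(\widetilde E;\widetilde E)$. These spectra are uniformly bounded above, so fixed points and Tate constructions commute with their colimit.

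The cofiber of $F_s\to Y_s$ is $Y_{ps}^{tC_p}$. By Lemma 3.1, the map $F_s^{tC_p}\to Y_s^{tC_p}$ is an equivalence, and $F_s^{t\mathbb T}\to Y_s^{t\mathbb T}$ is an equivalence mod $p$. Since $F^c(E)$ is bounded above and $p$-power torsion, $F^c(E)^{h\mathbb T}$ and $F^c(E)^{t\mathbb T}$ are $p$-power torsion. This gives the first two equivalences.

The fiber of $\varphi\colon\mathcal K^0\to\mathcal K^1$ is $F^c(E)^{h\mathbb T}$. Hence $G(\Gamma\mathcal K(E))$ is the fiber of $\mathrm{can}\colon F^c(E)^{h\mathbb T}\to F^c(E)^{t\mathbb T}$. This gives the third equivalence. ∎

### The trace

Fix a nonzero finite semisimple $\mathbb F_p$-algebra $k$, and put
$$A=\mathrm{End}_{\mathbb S}(k).$$
This is a matrix algebra over the Steenrod algebra spectrum. It is admissible, and $A_0=\mathrm{End}_{\mathbb F_p}(k)$ is Morita equivalent to $\mathbb F_p$. Lemma 5.4(1) gives
$$\pi_{-2}\Gamma TC^c(A)\cong\pi_{-2}\Gamma TC(\mathbb F_p)=\mathbb Q_p/\mathbb Z_p.$$
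This isomorphism defines the **trace**
$$\mathrm{tr}\colon\Gamma TC^c(A)\to\Sigma^{-2}I\mathbb S.$$
Restricting it to $G(\Gamma\mathcal K(A))\simeq\Sigma F^c(A)_{h\mathbb T}$ gives a $\mathbb T$-equivariant map
$$\lambda\colon F^c(A)\to\Sigma^{-3}I\mathbb S,$$
where the target has trivial action.

**Lemma 5.5.** *The map $\lambda$ is injective on $\pi_{-3}F(A_0)\cong\mathbb F_p$.*

*Proof.* By naturality and Morita invariance, we must show that
$$\Sigma F(\mathbb F_p)\to\Sigma F(\mathbb F_p)_{h\mathbb T}\to\Gamma TC(\mathbb F_p)$$
is injective on $\pi_{-2}$.

By (4.1), the homotopy orbit spectral sequence is concentrated in one parity. It collapses, so the first map is injective. The second map has cofiber $\Gamma TP(\mathbb F_p)$. By (F2), the map $\pi_{-1}\Gamma TC(\mathbb F_p)\to\pi_{-1}\Gamma TP(\mathbb F_p)$ is surjective. So the second map is also injective on $\pi_{-2}$. ∎

## 6. Duality for $THH$

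Let $R$ be any ring of finite type, and put $E=\mathrm{End}_R(k)$. The actions of $R$ and $E$ on $k$ commute, giving a ring map
$$R\otimes E\to A.$$

In this section, $M$ denotes a connective $R$-bimodule whose homotopy groups are finitely generated $\mathbb Z_p$-modules. Define an $E$-bimodule
$$M^!=\mathrm{Hom}_{R\otimes R^{op}}(M,A)\simeq\mathrm{Hom}_R(M\otimes_Rk,k).$$
Then $R^!=E$, and $E_0=\mathrm{End}_k(k)$.

Since $R$ is noetherian, connective modules with finitely generated homotopy groups have cell structures with finitely many cells in each degree. This applies to $k$, and then to $M\otimes_Rk$. So $E$ and $M^!$ are admissible. If $M$ is $c$-connective, then $M^!\le-c$.

Evaluation is a map of pairs $(R\otimes E,M\otimes M^!)\to(A,A)$. Because $R$ and $M$ are connective, it refines canonically to a map of filtered pairs
$$(R\otimes\widetilde E,\ M\otimes\widetilde{M^!})\to(\widetilde A,\widetilde A).\tag{6.1}$$
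We obtain a product $THH(R;M)\otimes F^c(E;M^!)\to F^c(A)$. Composing with $\lambda$ and taking the adjoint gives
$$\theta_{R,M}\colon THH(R;M)\to\Sigma^{-3}IF^c(E;M^!).$$
The target is $p$-complete, and we take the source to be $p$-completed. For $M=R$ this map is $\mathbb T$-equivariant.

**Theorem 6.1.** *$\theta_{R,M}$ is an equivalence.*

*Proof.* **Step 1: reduction to finite discrete $k$-bimodules.** Let $C(M)$ be the cofiber of $\theta_{R,M}$. By Lemma 5.2, $C$ preserves cofiber sequences. By Lemma 5.1, $C(M)$ is $c$-connective whenever $M$ is.

Suppose that $C$ vanishes on finite discrete $k$-bimodules. Then it vanishes on all $\pi$-finite $M$. For degreewise finite $M$ we get $C(M)\simeq C(\tau_{\ge c}M)$ for every $c$, so $C(M)=0$. For general $M$ we get $C(M)/p=C(M/p)=0$. Since $C(M)$ is $p$-complete, it vanishes.

**Step 2: reduction to $R=k$.** Let $M$ be a finite discrete $k$-bimodule, and put $M'=k\otimes_RM$. The dual of $M'$, formed over the ring $k$, is
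$$Q=\mathrm{Hom}_{k\otimes k^{op}}(M',A)\simeq\mathrm{Hom}_{R\otimes k^{op}}(M,A).$$
The second description makes $Q$ an $(E,E_0)$-bimodule. Restriction gives a map $Q\to M^!$ of such bimodules. We claim that
$$Q\otimes_{E_0}E\to M^!\tag{6.2}$$
is an equivalence.

Put $H=\mathrm{Hom}_R(M,k)$. It is a left $k$-module through the right action on $M$. Then (6.2) is the composition map
$$\mathrm{Hom}_k(k,H)\otimes_{E_0}\mathrm{End}_R(k)\to\mathrm{Hom}_R(k,H).$$
This map is an equivalence when $H$ is replaced by $k$. Our $H$ is a direct sum of shifts of retracts of $k$, with degrees tending to $-\infty$, and both sides preserve such sums. This proves the claim.

Since $E_0$ is semisimple, the Künneth isomorphism shows that $\widetilde Q\otimes_{E_0}\widetilde E\to\widetilde{M^!}$ is a filtered equivalence. Lemma 4.2 now gives two equivalences:
$$THH(R;M)\xrightarrow{\ \simeq\ }THH(k;M'),\qquad F^c(E_0;Q)\xrightarrow{\ \simeq\ }F^c(E;M^!).$$
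The evaluation maps for $(R,M)$ and for $(k,M')$ restrict to the same map of pairs $(R\otimes E_0,M\otimes Q)\to(A,A)$. Both constructions use the same $\lambda$. So these equivalences identify $\theta_{R,M}$ with $\theta_{k,M'}$.

**Step 3: the case $R=k$.** By Step 1 and semisimplicity, we may assume $M=k\otimes_{\mathbb F_p}k$. Then $M^!=A_0$ is discrete. So $F^c(E_0;M^!)=F(E_0;A_0)$, and the product lands in $F(A_0)$.

The relevant map of discrete pairs is $\mathbb F_p$-bilinear. By Lemma 4.3(1), the pairing on homotopy groups is therefore the tensor product of
$$\pi_iTHH(\mathbb F_p)\otimes\pi_{-3-i}F(\mathbb F_p)\to\pi_{-3}F(\mathbb F_p)$$
with
$$HH_0(k;M)\otimes HH_0(E_0;A_0)\to HH_0(A_0)=\mathbb F_p,$$
followed by the injection of Lemma 5.5.

The first pairing is perfect by (4.1). The second is
$$k\otimes A_0/[E_0,A_0]\to\mathbb F_p,\qquad x\otimes g\mapsto\mathrm{trace}(xg).$$
Under the nondegenerate trace form on $A_0$, the annihilator of $[E_0,A_0]$ is the centralizer of $E_0$. As $E_0$ consists of the right multiplications on $k$, this centralizer is $k$. So the second pairing is perfect too. ∎

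## 7. Proof of Theorem C

**Lemma 7.1.** *Let $K,K',K''$ be diagrams of spectra of shape $\bullet\rightrightarrows\bullet$. Suppose given a pairing $K\otimes K'\to K''$ and a map $\lim K''\to J$. Assume that the pairings*

* *(i)* $K^0\otimes G(K')\to G(K'')\to\lim K''\to J$,
* *(ii)* $K^1\otimes\Sigma^{-1}K'^1\to\Sigma^{-1}K''^1\to\lim K''\to J$

*identify $K^0$ and $K^1$ with the $J$-duals of the second factors. Then $\lim K\to\mathrm{Hom}(\lim K',J)$ is an equivalence.*

*Proof.* There are fiber sequences of diagrams
$$(0\rightrightarrows K^1)\to K\to(K^0\rightrightarrows0),$$
$$(G(K')\rightrightarrows0)\to K'\to(K'^1\times K'^1\rightrightarrows K'^1).$$
The tensor product of the two left-hand diagrams is zero. Hence the pairing induces a map from the fiber sequence
$$\Sigma^{-1}K^1\to\lim K\to K^0$$
to the fiber sequence
$$\mathrm{Hom}(K'^1,J)\to\mathrm{Hom}(\lim K',J)\to\mathrm{Hom}(G(K'),J).$$
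Up to shift and sign, the outer maps are adjoint to (ii) and (i). So they are equivalences, and therefore so is the middle map. ∎

*Proof of Theorem C.* Put $X=THH(R)$ and $F=F^c(E)$. The map (6.1) for $M=R$ gives a pairing $K\otimes K'\to K''$, where
$$K=(X^{h\mathbb T}\rightrightarrows X^{t\mathbb T}),\qquad K'=\Gamma\mathcal K(E),\qquad K''=\Gamma\mathcal K(A).$$
We apply Lemma 7.1 with the trace $\mathrm{tr}$ and $J=\Sigma^{-2}I\mathbb S$.

The equivalences in Lemma 5.4(2) are induced by the maps $F_s\to Y_s$, which respect products with $X$. So (i) and (ii) are induced by the equivariant product $X\otimes F\to F^c(A)$.

By the definition of $\lambda$, the adjoint of (i) is
$$\theta_{R,R}^{h\mathbb T}\colon X^{h\mathbb T}\to(\Sigma^{-3}IF)^{h\mathbb T}=\Sigma^{-2}I(\Sigma F_{h\mathbb T}).$$
It is an equivalence by Theorem 6.1.

Up to sign, the boundary map $\Sigma^{-1}K''^1\to\lim K''$ factors as
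$$\Sigma^{-1}F^c(A)^{t\mathbb T}\to\Sigma F^c(A)_{h\mathbb T}\to\Gamma TC^c(A),$$
because $\mathrm{can}-\varphi$ restricts to $\mathrm{can}$ on the fiber of $\varphi$. Hence the adjoint of (ii) is
$$X^{t\mathbb T}\xrightarrow{\theta_{R,R}^{t\mathbb T}}(\Sigma^{-3}IF)^{t\mathbb T}\to\Sigma^{-1}I(F^{t\mathbb T}),$$
where the last map is that of Lemma 2.1. Both maps are equivalences. Lemma 7.1 now gives $TC(R)\simeq\Sigma^{-2}I\Gamma TC^c(E)$. ∎

## 8. Regular rings

Let $R$ be regular of fp-type $\le n$. Put $X=THH(R)$, $X'=THH(R^{op})$ and $E=\mathrm{End}_R(k)$.

The thick subcategory generated by $k$ lies in the category of perfect left $R$-modules. By Morita invariance, its inclusion gives a cyclotomic map $THH(E)\to X'$. Composing with the maps $Y_s\to THH(E)$, we obtain
$$\iota\colon TC^c(E)\to TC(R^{op}).$$

**Lemma 8.1.** *The map $THH(E)\to X'$ becomes an equivalence after tensoring with any finite spectrum of type $\ge n+1$.*

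*Proof.* Let $V$ have type $n+1$. The modules $k$ and $R\otimes V$ generate the same thick subcategory. Indeed, $R\otimes V$ is $\pi$-finite, so it is built from retracts of $k$. Conversely, $k$ is a retract of a shift of $k\otimes V$, and $k\otimes V$ is built from $R\otimes V$ because $k$ is perfect.

Up to idempotent completion, the Verdier quotient by this subcategory is the category of perfect $L_n^fR$-modules. By the localization theorem for $THH$ [BM2], the cofiber of our map is, before $p$-completion, $THH(L_n^fR^{op})$. This spectrum is $L_n^f$-local, since $L_n^f$ is smashing. So it is killed by $V$. ∎

**Theorem 8.2.** *The map $\iota$ induces an equivalence $\Gamma TC^c(E)\simeq C^f_{n+1}TC(R^{op})$.*

*Proof.* Choose $U$ as in Proposition 4.4. We first show that $\iota\otimes DU$ is an equivalence.

Theorem 6.1 and Lemmas 2.1 and 5.4 give equivariant equivalences
$$X^{tC_p}\simeq\Sigma^{-2}I(F^c(E)^{tC_p})\simeq\Sigma^{-2}I(Y^t).$$
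So $I(Y^t\otimes DU)$ is degreewise finite and $\mathbb T$-nilpotent. It follows that $Y^t\otimes DU$ is degreewise finite. It is then equivalent to its double dual, and hence is $\mathbb T$-nilpotent.

By (5.1) and Lemma 8.1, the composite
$$F^c(E)^{t\mathbb T}\to\mathcal K^1\to X'^{\,t\mathbb T}$$
is therefore an equivalence after tensoring with $DU$. The same holds for the first map by Lemma 5.4, and hence for the second.

On the fibers of $\mathrm{can}$, the comparison map is $\Sigma THH(E)_{h\mathbb T}\to\Sigma X'_{h\mathbb T}$. By Lemma 8.1 it too is an equivalence after tensoring with $DU$. So the same holds for $\mathcal K^0\to X'^{\,h\mathbb T}$. Taking equalizers, we find that $\iota\otimes DU$ is an equivalence.

Let $Q$ be the cofiber of $\iota$. By the thick subcategory theorem, $Q$ is killed by every finite spectrum of sufficiently large type.

For $m\ge n+2$ we have $Q\otimes T(m)=0$. Indeed, $TC^c(E)$ is bounded above by Lemma 5.4(1), so it is $T(m)$-acyclic. The ring $R$ is acyclic for $T(m-1)$ and $T(m)$, so $TC(R^{op})$ is $T(m)$-acyclic by (F4).

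Suppose that $m\ge n+2$ and that $Q$ is killed by the finite spectra of type $m+1$. Let $V$ have type $m$, with $v_m$-self map $v$. Then $v$ is invertible on $Q\otimes V$, so
$$Q\otimes V\simeq Q\otimes V[v^{-1}]=0.$$
By descending induction, $Q$ is killed by all finite spectra of type $\ge n+2$. Thus $C^f_{n+1}Q=0$.

Finally, a bounded above $p$-power torsion spectrum is $T(m)$-acyclic for all $m\ge0$. Hence $C^f_{n+1}TC^c(E)\simeq\Gamma TC^c(E)$. ∎

*Proof of Theorems A and B.* Theorems C and 8.2 together give the equivalence in Theorem B.

By Lemma 5.4(1) and (F2), $\Gamma TC^c(E)\le-1$. So $C^f_{n+1}TC(R^{op})\le-1$, and $TC(R)$ is $(-1)$-connective. The same statements hold with $R$ and $R^{op}$ exchanged. This proves the second assertion of Theorem A.

For $V$ of type $\ge n+2$, we obtain
$$\pi_i(TC(R)\otimes V)\cong\mathrm{Hom}\big(\pi_{-2-i}(TC(R^{op})\otimes DV),\ \mathbb Q_p/\mathbb Z_p\big).$$
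Both spectra are bounded below, so $TC(R)\otimes V$ is bounded.

Apply the same formula to $R^{op}$ and $DV$. It shows that each $\pi_i(TC(R)\otimes V)$ is abstractly isomorphic to its double dual. These groups have bounded exponent, and the dual of an infinite abelian group of bounded exponent has strictly larger cardinality. So they are finite. This proves Theorem A and the perfectness of the pairings.

If $R$ is $\mathbb E_\infty$, then $E$ is an $R$-algebra, and $R\otimes E\to A$ factors through the action $R\otimes E\to E$. So the pairing is the action of $TC(R)$ on $\Gamma TC^c(E)$, followed by
$$\Gamma TC^c(E)\to\Gamma TC^c(A)\xrightarrow{\mathrm{tr}}\Sigma^{-2}I\mathbb S.$$
The map $\iota$ is $TC(R)$-linear, because it comes from the inclusion of a tensor ideal. This proves the last assertion of Theorem B. ∎

*Proof of Corollary D.* (1) The $p$-completed fiber of $K\to TC$ is unchanged on passing from $R$ to $\pi_0R$ [DGM]. It is also unchanged along the henselian surjection $\pi_0R\to k$ [CMM]. For $k$ it is a finite sum of copies of $\Sigma^{-2}\mathbb Z_p$, by Quillen's calculation and (F2). So Theorem A gives the upper bound.

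If $R$ is $\mathbb E_\infty$ and $T(n)\otimes R\ne0$, then $T(n+1)\otimes K(R)\ne0$ by the redshift theorem of [BSY]. This excludes fp-type $\le n$.

(2) Tensor the sequence $C^f_{n+1}TC(R^{op})\to TC(R^{op})\to L^f_{n+1}TC(R^{op})$ with $DV$, and dualize. By Theorem B we get a cofiber sequence
$$\Sigma^{-2}I(TC(R^{op})\otimes DV)\to TC(R)\otimes V\to\Sigma^{-1}I\big(v^{-1}(TC(R^{op})\otimes DV)\big).$$
The first term is bounded above, so it vanishes after inverting $v$. The map $v$ is already invertible on the last term. Hence
$$v^{-1}(TC(R)\otimes V)\simeq\Sigma^{-1}I\big(v^{-1}(TC(R^{op})\otimes DV)\big).$$

By Theorem A, the cofiber of $v$ on the bounded below spectrum $TC(R)\otimes V$ is $\pi$-finite. So $TC(R)\otimes V$ is degreewise finite, and $v$ acts by isomorphisms in large degrees. The periodic groups are therefore finite. By (F4), they are the corresponding groups for $K(B)$ and $K(B^{op})$. ∎
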